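\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Setup}[Theorem]{Setup}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\renewcommand{\O}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\bB}{\mathbf B}
\newcommand{\bO}{\mathbf O}
\newcommand{\bP}{\mathbf P}
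\newcommand{\BdR}{\mathbb B_{\mathrm{dR}}^+}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR}}^+}
\newcommand{\wt}{\widetilde}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\proet}{\text{\rm pro\'et}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}

\title{Towers of finite different over rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth rigid space $X$ over a $p$-adic field, we determine the pro-finite-\'etale towers over $X$ on which Fontaine's map $\OB\to\Oh$ is an isomorphism. They are exactly the towers whose different is bounded above each divisorial point. For quasi-compact $X$, finitely many such points suffice. Every such tower is a sousperfectoid adic space whose continuous differentials are pulled back from $X$.

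We also extend Sen's theorem on $\mathbb C_p$-admissible representations to local systems on $X$: if the associated $v$-vector bundle is \'etale, then the local system extends to a formal model of an explicit finite \'etale cover. These results prove two conjectures of Howe and Klevdal, on potentially unramified towers and on variations of $p$-adic Hodge structure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L$ be an algebraic extension of $\Q_p$. By work of Tate \cite{Tat67}, Coates--Greenberg \cite{CG96} and Iovita--Zaharescu \cite{IZ99}, the map
\[\theta\colon (B_{\mathrm{dR}}^+)^{\Gal(\overline L/L)}\lra\widehat L\]
is an isomorphism if and only if the differents of the finite subextensions of $L$ have bounded valuation. In this article, we prove a version of this theorem in every dimension.

Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field, and let $X$ be a smooth rigid space over $K$. Let $\wt X=(X_i)_{i\in I}$ be a tower of finite \'etale covers of $X$, not necessarily Galois. The sheaves on Scholze's pro-\'etale site \cite{Sch13} restrict to sheaves on the topological space $|\wt X|=\varprojlim|X_i|$, and we study the map
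\begin{equation}\label{eq:theta}
\theta\colon\OB\big|_{|\wt X|}\lra\Oh\big|_{|\wt X|}.
\end{equation}
If it is an isomorphism, then the connection on $\OB$ allows one to differentiate completed functions on $\wt X$. This is what one needs in order to study period maps which are only defined at infinite level. With this application in mind, Howe and Klevdal conjectured that for a potentially unramified tower, \eqref{eq:theta} is an isomorphism and $\wt X$ is an adic space which behaves like a smooth rigid space; see \cite[Conjecture~4.1.7]{HK26}.

Our main result identifies all towers for which \eqref{eq:theta} is an isomorphism. Call $x\in X$ \emph{divisorial} if it is a Shilov point of an affinoid open. Its completed residue field $\cH(x)$ is then discretely valued. Let $\delta_x(\wt X)$ be the supremum of the valuations of the differents of $\cH(y)/\cH(x)$, where $y$ runs through the points above $x$ in all the $X_i$. Call an affinoid \emph{small} if it has a toric chart (see Setup~\ref{setup}).

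\begin{Theorem}\label{t:main}
The following are equivalent:
\begin{enumerate}
\item The map \eqref{eq:theta} is an isomorphism.
\item $\delta_x(\wt X)<\infty$ for every divisorial point $x\in X$.
\item $X$ has a cover by small affinoids such that $\delta_x(\wt X)<\infty$ at their Shilov points.
\end{enumerate}
\end{Theorem}

We then say that $\wt X$ has \emph{finite different}. For quasi-compact $X$, condition (3) involves only finitely many points, so the theorem includes a purity statement. Classical points cannot be used in place of divisorial ones; see Example~\ref{ex:classical}. Towers of finite different have the following structure.

\begin{Theorem}\label{t:structure}
Assume that $\wt X$ has finite different.
\begin{enumerate}
\item The ringed space $(|\wt X|,\Oh)$, with its valuations, is a sousperfectoid adic space $f\colon\cX\to X$, and $\cX^\diamondsuit=\varprojlim X_i^\diamondsuit$.
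\item The affinoid opens of $\cX$ are exactly the preimages of the affinoid opens of the $X_i$.
\item The connection on $\OB$ induces a derivation $d\colon\O_{\cX}\to f^*\Omega_X$. On any affinoid open $\Spa(B,B^+)\subseteq\cX$, it is the universal continuous $K$-derivation from $B$ to a Banach $B$-module.
\item Let $\mu$ be a cocharacter of a connected linear algebraic group over $K$. Let $\Gr_\mu$ be the associated Schubert cell in the $\BdR$-affine Grassmannian and $\Fl_\mu$ the associated flag variety. Then the Bia\l{}ynicki-Birula map
\[\Gr_\mu(\cX^\diamondsuit)\lra\Fl_\mu(\cX^\diamondsuit)=\Fl_\mu(\cX)\]
is injective. Its image consists of the filtrations that satisfy Griffiths transversality.
\end{enumerate}
\end{Theorem}

For the trivial tower, \eqref{eq:theta} is an isomorphism by the computations of \cite[Section~6]{Sch13}, and part (4) is a theorem of Howe--Klevdal \cite[Theorem~5.4]{HKII} which builds on \cite[Section~7]{Sch13}.

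We call $\wt X$ \emph{potentially unramified} if it is covered by preimages of opens $V\subseteq X_i$ over which all the covers $X_j\to X_i$ are unramified. Here one may ask for unramified residue field extensions at the classical points, or at all points, or for all the covers to extend to finite \'etale covers of one formal model of $V$. The next statement holds under the weakest of these conditions.

\begin{Corollary}\label{c:HK1}
A potentially unramified tower has finite different. Thus \eqref{eq:theta} is an isomorphism and the conclusions of Theorem~\ref{t:structure} hold, as predicted by \cite[Conjecture~4.1.7]{HK26}.
\end{Corollary}

\subsection{Sen's theorem on rigid spaces}
Sen proved that a $p$-adic representation of $\Gal(\overline K/K)$ becomes trivial as a semilinear representation over the completion of $\overline K$ if and only if inertia acts through a finite quotient \cite{Sen80}. The following relative version provides potentially unramified towers in the strongest of the above senses.

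\begin{Theorem}\label{t:Sen}
Assume that $X$ is quasi-compact and quasi-separated. Let $\mathbb L$ be a $\Z_p$-local system on $X$, and let $Y\to X$ be the finite \'etale cover parametrising bases of\/ $\mathbb L/2p$. The following are equivalent:
\begin{enumerate}
\item The $\Oh$-module $\mathbb L\otimes\Oh$ is free \'etale-locally on $X$.
\item At every classical point of $X$, inertia acts on $\mathbb L$ through a finite quotient.
\item The pullback of\/ $\mathbb L$ to $Y$ extends to a $\Z_p$-local system on a formal model of\/ $Y$.
\end{enumerate}
\end{Theorem}

The proof combines Sen's theorem with results of Kerz--Schmidt \cite{KS10} and Hartl \cite{Har03}. Related results are the pointwise criteria of Guo--Yang \cite{GY24}, which start from a given smooth or semistable model, and the monodromy theorems for de Rham local systems in \cite{DMY26,Du26}. Over $\mathbb C_p$, Qiu--Yu \cite{QY26} prove an analogue of Sen's theorem at type~2 points of curves. In our situation, the cover is finite and explicit, there is no assumption on the reduction of $X$, and one model serves for the whole tower.

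A variation of $p$-adic Hodge structure on $X$ gives rise to a covering space of $X$ on which its Hodge period map is defined. This is a torsor under a $p$-adic Lie group $J$; see Section~\ref{s:variations}. Howe and Klevdal conjectured that it is potentially unramified \cite[Sections~1.1 and~4]{HK26}. We prove this as well.

\begin{Corollary}\label{c:HK2}
Let $P\to X$ be the $J$-torsor attached to a variation of $p$-adic Hodge structure, and let $H\subseteq J$ be any torsion-free compact open subgroup. Over any quasi-compact quasi-separated open of $P/H$, the $H$-torsor $P\to P/H$ extends to a pro-finite-\'etale $H$-torsor on a formal model. In particular, $P$ is represented by an adic space with the properties of Theorem~\ref{t:structure}.
\end{Corollary}

\subsection{The trace pairing}
Let $X=\Spa(A)$ be small, let $X_i=\Spa(A_i)$, and let $A_\infty$ be the ring of the perfectoid toric cover. To describe $\wt X$, one would like to descend from its pullback to this cover. The difficulty is that $A_i\otimes_AA_\infty$ has two natural norms, the tensor norm and the spectral norm, and in general their ratio is unbounded along the tower.

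We compare them using the trace pairing of $A_i$ over $A$, as Tate did for local fields. The estimate only requires a bound on the dual lattice of $A_i^\circ$. As $A_i^\circ$ is normal, such a bound can be checked in codimension one, that is, at the Shilov points. We therefore need no control over the singularities of the $A_i^\circ$. Once the two norms are uniformly equivalent, all Galois cohomology can be computed in a Banach space that does not depend on the tower.

For the converse, the open mapping theorem turns bijectivity of \eqref{eq:theta} into a uniform bound on first derivatives. Fontaine's description of K\"ahler differentials converts this into a bound on the different.

\section*{Setup and notation}
We fix $K$ as above, with uniformiser $\pi$ and residue field $k$. Valuations are normalised by $v(p)=1$. Rigid spaces are regarded as adic spaces, and $\Spa(A)$ means $\Spa(A,A^\circ)$. The space $X$ is smooth, and we may assume that it has pure dimension $d$. We write $\D^m$ for the closed unit polydisc.

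A \emph{tower} over $X$ is a cofiltered system $\wt X=(X_i)_{i\in I}$ of finite \'etale covers with surjective transition maps. We regard it as an object of the site $X_{\proet}$ of \cite{Sch13}, and we use $\OB$ as defined in the corrigendum to that article. Every object of $X_{\proet}$ is a tower over a space \'etale over $X$, so our results apply to all of them. For an open $V\subseteq X_i$, we write $V_j$ and $\wt V$ for its preimages in $X_j$ and $\wt X$.

Since $K$ is discretely valued, every $K$-Banach space $B$ is isomorphic to a space of null families $c_0(\Sigma,K)$. By the open mapping theorem, $B\hot_K-$ therefore preserves exact sequences $0\to M_0\to M_1\to M_2$ of Banach spaces and continuous maps.

Let $\Spa(A)\subseteq X$ be an affinoid open. Then $A^\circ$ is normal, topologically of finite type over $\O_K$, and excellent. If $A'$ is finite \'etale over $A$, then $A'^\circ$ is finite over $A^\circ$. The Shilov points $x$ of $\Spa(A)$ correspond to the minimal primes $\mathfrak p$ of $\pi A^\circ$, and $\O_{\cH(x)}$ is the completion of $A^\circ_{\mathfrak p}$. For these facts, see \cite[Chapter~6]{BGR84}, \cite{Val76} and \cite[Proposition~2.4.4]{Ber90}.

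\section{Towers of finite different}

In this section, we construct the adic space $\cX$ and describe its affinoid opens.

\subsection{The different of a tower}

\begin{Definition}
A point $x\in X$ of rank one is \emph{divisorial} if the residue field of $\cH(x)$ has transcendence degree $d$ over $k$. For such $x$, we set
\[\delta_x(\wt X):=\sup\big\{v(\mathfrak D_{\cH(y)/\cH(x)})\ \big|\ i\in I,\ y\in X_i\text{ above }x\big\}.\]
The tower has \emph{finite different} if $\delta_x(\wt X)<\infty$ for all divisorial $x$.
\end{Definition}

Shilov points are divisorial. Conversely, a divisorial point is a Shilov point of every sufficiently small affinoid neighbourhood: it suffices that lifts of a transcendence basis of the residue field are defined and power-bounded there. So this agrees with the terminology of the introduction.

\begin{Lemma}\label{l:basic}\leavevmode
\begin{enumerate}
\item If $\wt X$ has finite different, then it has finite different as a tower over each $X_i$, and so does its pullback along any smooth morphism $X'\to X$.
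\item Assume that $X=\Spa(A)$ and $X_i=\Spa(A_i)$. Let $c$ be an integer with $\delta_x(\wt X)\leq c$ at all Shilov points of $X$. Then every $a\in A_i$ with $\Tr_{A_i/A}(aA_i^\circ)\subseteq A^\circ$ lies in $p^{-c}A_i^\circ$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Smooth morphisms send divisorial points to divisorial points, by Abhyankar's inequality on the fibres. The first claim now follows from the multiplicativity of the different. For the second, let $L'/L$ be a finite extension and $E/L$ any extension of complete discretely valued fields. The maximal order of $L'\otimes_LE$ contains $\O_{L'}\otimes\O_E$, so its trace dual is contained in $\mathfrak D_{L'/L}^{-1}\otimes\O_E$. Thus base change does not increase the valuation of the different.

(2) As $A_i^\circ$ is normal, it suffices to show that $p^ca$ is integral at each height one prime containing $\pi$. Such a prime lies over the prime of a Shilov point $x$. We have $A_i^\circ\otimes_{A^\circ}\O_{\cH(x)}=\prod_{y\mid x}\O_{\cH(y)}$, so by linearity the assumption places $a$ in the inverse different of each $\cH(y)/\cH(x)$.
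\end{proof}

Towers that are tamely ramified at all divisorial points have finite different, so the class is larger than that of potentially unramified towers. On the other hand, the condition cannot be tested at classical points.

\begin{Example}\label{ex:classical}
Let $K=\Q_p$ and $X=\D^1$, with coordinate $T$. For $n\geq2$, define $Y_n\to X$ by
\[y^{p^n}+p^{n-1}y=\big(T^{p^{n!}}-T\big)^{N_n},\]
where $N_n$ is large and prime to $p$. The derivative $p^{n-1}(1+py^{p^n-1})$ is invertible, so this cover is finite \'etale. At the Gauss point, the equation is irreducible modulo $p$, and the different has valuation $n-1$. At a classical point of degree at most $n$, the right-hand side has valuation at least $N_n/n$. By Hensel's lemma, the fibre is then isomorphic to that of $y^{p^n}+p^{n-1}y=0$, which is tame. Hence the tower $(Y_2\times_X\dots\times_XY_n)_n$ has bounded different above each classical point, but not above the Gauss point.
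\end{Example}

\subsection{Comparison with the toric cover}

\begin{Setup}\label{setup}
An affinoid open $U=\Spa(A)\subseteq X$ is \emph{small} if it has a morphism to the torus $\Spa(K\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle)$ that is a composition of rational embeddings and finite \'etale maps. Small affinoids form a basis of the topology. Fix one together with its chart, and fix a compatible system of roots of unity $\epsilon=(\zeta_{p^n})_n$.

Let $U_\infty\to U$ be obtained by adjoining all $\zeta_{p^n}$ and all $T_j^{1/p^n}$. This is a torsor under
\[\Gamma=\Delta\rtimes\Gamma_0,\qquad\Delta=\Z_p^d,\qquad\Gamma_0=\Gal(K(\mu_{p^\infty})/K).\]
The generator $\gamma_j\in\Delta$ multiplies $T_j^{1/p^n}$ by $\zeta_{p^n}$, and $\Gamma_0$ fixes the $T_j^{1/p^n}$. Let $K_\infty$ be the completion of $K(\mu_{p^\infty})$, and consider the Banach representation of $\Gamma$
\[W:=\widehat{\bigoplus}_{\alpha\in(\Z[1/p]\cap[0,1))^d}K_\infty T^\alpha.\]
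By \cite[Example~4.4, Lemma~4.5]{Sch13}, $U_\infty$ is affinoid perfectoid with ring $A_\infty=A\hot_KW$.

Write $U_i=\Spa(A_i)$. Let $B$ and $S$ be the completions of $\varinjlim A_i$ and $\varinjlim A_i\otimes_AA_\infty$ for the spectral norms. By \cite[Lemma~4.6]{Sch13}, $\wt U\times_UU_\infty$ is affinoid perfectoid with ring $S$.
\end{Setup}

The following estimate is the basis for everything else.

\begin{Proposition}\label{p:tensor}
If $\delta_x(\wt X)<\infty$ at the Shilov points of $U$, then the natural map
\[B\hot_KW\lra S\]
is a $\Gamma$-equivariant isomorphism of Banach $B$-modules.
\end{Proposition}

\begin{proof}
Choose an isomorphism $c_0(\Sigma,K)\cong W$, and let $(w_s)_{s\in\Sigma}$ be the resulting basis. Every $g\in A_i\otimes_AA_\infty=A_i\hot_KW$ has a unique expansion $g=\sum a_sw_s$ with $a_s\in A_i$ tending to $0$. Write $|\cdot|$ for spectral norms, and put $\|g\|:=\sup_s|a_s|$. The completions of $\varinjlim A_i\hot_KW$ for $\|\cdot\|$ and $|\cdot|$ are $B\hot_KW$ and $S$. It thus suffices to show that the two norms are equivalent, with constants independent of $i$.

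One inequality holds because the $w_s$ are bounded. For the other, let $\lambda_s\colon A_\infty\to A$ be the coefficient of $w_s$. As $A_\infty^\circ$ is bounded, there is an integer $c_0$ with $\lambda_s(A_\infty^\circ)\subseteq p^{-c_0}A^\circ$ for all $s$. Assume that $|g|\leq1$, and let $b\in A_i^\circ$. At each geometric point, $\Tr(gb)$ is a sum of values of $gb$, so $\Tr(gb)\in A_\infty^\circ$. Therefore
\[\Tr(a_sb)=\lambda_s(\Tr(gb))\in p^{-c_0}A^\circ.\]
Lemma~\ref{l:basic}(2) gives $a_s\in p^{-c-c_0}A_i^\circ$ for all $s$, with $c$ independent of $i$.
\end{proof}

We next compute the cohomology that we need. This is a form of the calculations in \cite{Hyo86} and \cite[Proposition~6.16]{Sch13}. Let $P_n$ be the space of homogeneous polynomials of degree $n$ over $\Q_p$ in variables $t,u_1,\dots,u_d$. We let $\Delta$ fix $t$ and act by $\gamma_ju_l=u_l-\delta_{jl}t$. We let $\Gamma_0$ fix the $u_l$ and act on $t$ by the cyclotomic character.

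\begin{Lemma}\label{l:cohomology}
Let $M$ be a $K$-Banach space with trivial $\Gamma$-action.
\begin{enumerate}
\item We have $(M\hot_KW)^\Gamma=M$ and $(M\hot_KW(m))^\Gamma=0$ for $m\neq0$.
\item We have $H^q_{\mathrm{cts}}(\Gamma,M\hot_KW\otimes_{\Q_p}P_n)=0$ for $q=0,1$ and $n\geq1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The functor $M\hot_K-$ is left exact and commutes with continuous cochains, so we may assume that $M=K$. Write $W=K_\infty\oplus W_1\oplus\dots\oplus W_d$, where $W_j$ is the closed span of the $K_\infty T^\alpha$ for which $\alpha_j$ is the first non-zero entry. On each summand of $W_j\otimes P_n$, the operator $\gamma_j-1$ has the form $(\zeta-1)+\zeta N$. Here $N$ is a fixed nilpotent operator and $\zeta\neq1$ is a root of unity, so $|\zeta-1|\geq|p|$. Hence $\gamma_j-1$ has a continuous inverse on $W_j\otimes P_n$, and this module has no $\Delta$-cohomology. We may thus replace $W$ by $K_\infty$.

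By Tate \cite[Section~3]{Tat67}, we have $K_\infty^{\Gamma_0}=K$ and $H^q_{\mathrm{cts}}(\Gamma_0,K_\infty(m))=0$ for $q=0,1$ and $m\neq0$. This proves (1).

For (2), put $y_j=u_j/t$. Then $P_n=t^n\Q_p[y]_{\leq n}$, and $\Delta$ acts by translations. Thus $P_n^\Delta=\Q_p(n)$. The Koszul complex of the difference operators $\gamma_j-1$ on $\Q_p[y]$ has cohomology only in degree $0$. It follows that
\[H^1_{\mathrm{cts}}(\Delta,P_n)=t^n\big(\Q_p[y]/\Q_p[y]_{\leq n}\big)^\Delta=t^n\big(\Q_p[y]_{\leq n+1}/\Q_p[y]_{\leq n}\big),\]
which is a sum of copies of $\Q_p(-1)$. Tate's theorem and the inflation-restriction sequence now give (2).
\end{proof}

We have $|\Spa(B)|=|\wt U|$, and the rational subsets are the $\wt V$ for $V$ rational in some $U_i$; see \cite[Section~2.4]{SW13}. Let $B_V$ and $S_V$ be the corresponding rational localisations of $B$ and $S$.

\begin{Corollary}\label{c:adic}
Under the assumption of Proposition~\ref{p:tensor}, the ring $B$ is sousperfectoid, and
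\[S_V=B_V\hot_KW,\qquad\Oh(\wt V)=B_V\]
for all rational $V\subseteq U_i$. Thus $(|\wt U|,\Oh)$ is the adic space $\Spa(B)$. Its diamond is $\varprojlim U_i^\diamondsuit$.
\end{Corollary}

\begin{proof}
Compose the projection $W\to K_\infty$ with a continuous $K$-linear projection $K_\infty\to K$. By Proposition~\ref{p:tensor}, this defines a continuous $B$-linear and $\Delta$-invariant retraction
\begin{equation}\label{eq:rho}
\rho\colon S\lra B.
\end{equation}
Hence $B$ is sousperfectoid, so it is stably uniform and sheafy \cite[Section~6.3]{SW20}. Next, we have $S_V=B_V\hot_BS=B_V\hot_KW$. This is the ring of the affinoid perfectoid $\Gamma$-torsor $\wt V\times_UU_\infty$ over $\wt V$. Therefore $\Oh(\wt V)=S_V^\Gamma=B_V$ by Lemma~\ref{l:cohomology}(1). Finally, compatible maps from the $(A_i,A_i^\circ)$ to a perfectoid pair extend uniquely to $(B,B^\circ)$, because $B^\circ$ is the $p$-adic completion of $\varinjlim A_i^\circ$.
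\end{proof}

This proves Theorem~\ref{t:structure}(1).

\subsection{Affinoid subspaces}
The conjecture of Howe--Klevdal concerns derivations on arbitrary affinoid opens of $\cX$. To treat these, we show that they all come from finite level.

\begin{Proposition}\label{p:affinoid}
Assume that $\wt X$ has finite different.
\begin{enumerate}
\item If $V\subseteq X_i$ is affinoid, then $\wt V\subseteq\cX$ is affinoid. Its ring of functions is sousperfectoid and is the completion of $\varinjlim_j\O(V_j)$ for the spectral norm.
\item Every affinoid open of $\cX$ is of this form.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) We first realise $V$ as a retract of a small affinoid. This is a tubular neighbourhood as in \cite{Kie67}, which we obtain by spreading out a section from a limit; compare \cite[Section~2.2]{Heu26} for this technique.

Choose a closed immersion $V\subseteq\D^m$, defined by functions $h_1,\dots,h_r$. Choose a complement $\mathcal N$ to the tangent bundle of $V$ in $\O_V^m$. The map $(x,n)\mapsto x+n$ on the total space of $\mathcal N$ is \'etale along the zero section. It therefore restricts to an \'etale map $E\to\D^m$ on a quasi-compact neighbourhood $E$ of the zero section.

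The rational subsets $N^{(e)}=\{|h_1|,\dots,|h_r|\leq|\pi^e|\}$ of $\D^m$ satisfy $V^\diamondsuit=\varprojlim_eN^{(e),\diamondsuit}$. By \cite[Proposition~11.23, Lemma~15.6]{Sch22}, the zero section $V\to E$ extends to a morphism $N\to E$ over $\D^m$ for some $N=N^{(e)}$. This morphism is \'etale, so its composition with $E\to V$ is a smooth retraction $N\to V$. The affinoid $N$ is small, because $\D^m$ is isomorphic to a rational subset of the torus.

By Lemma~\ref{l:basic}(1), Corollary~\ref{c:adic} applies to the pullback $\wt N$ of $\wt V$ to $N$. Let $B$ be the completion of $\varinjlim\O(V_j)$. Then $B\to\Oh(\wt V)$ is a retract of the corresponding map for $N$, so it is an isomorphism. Moreover, $B$ is a retract of a sousperfectoid ring, hence sousperfectoid. For rational $V'\subseteq V_j$, the associated localisation of $B$ is then uniform and has $\varinjlim_l\O(V'_l)$ as a dense subring. By what we have just shown, applied to $V'$, it equals $\Oh(\wt V')$. Thus $\wt V=\Spa(B)$.

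\medskip

(2) Let $\cV=\Spa(R,R^+)$ be an affinoid open of $\cX$. We construct a formal model at finite level and use it to produce functions.

\emph{Step 1: the formal model.} Cover $\cV$ by opens as in (1). By \cite[Lemma~2.6]{Hub94}, this cover is refined by a standard rational cover
\[\cV^a=\{|g_b|\leq|g_a|\text{ for all }b\},\qquad 0\leq a\leq r,\]
where $g_0,\dots,g_r\in R^+$ and $\pi^e\in\sum g_aR^+$ for some $e$. Each $\cV^a$ is rational in an open as in (1). So for large $i$, it is the preimage of an affinoid $V^a\subseteq X_i$. We claim that $V=\bigcup_aV^a$ is affinoid once $i$ is large enough.

By (1), we have $\O^+(\cV^a)/\pi^n=\varinjlim_j\O^+(V^a_j)/\pi^n$, with injective and finite transition maps, and likewise on intersections. By the definition of rational localisation, $\O^+(\cV^a)/\pi$ is integral over $R^+[g_0/g_a,\dots,g_r/g_a]$. As $\O^+(V^a)/\pi$ is of finite type over $k$, there are $h_1,\dots,h_s\in R^+$ such that for each $a$, the ring $\O^+(\cV^a)/\pi$ is already integral over the subalgebra generated by the $h_l$ and the $g_b/g_a$. Increase $i$ so that all these elements lie in $\O^+(V^a)/\pi$, and so that there are $g'_a\in\O^+(V^a)$ with $g'_a\equiv g_a\bmod\pi^{e+1}$.

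Now $V^a\cap V^b$ is the generic fibre of the open subscheme of $\Spf\O^+(V^a)$ where $g_b/g_a$ is invertible. Hence the $\Spf\O^+(V^a)$ glue to a normal formal model $\mathfrak V$ of $V$. The $g'_a$ generate an invertible ideal $\cI$ that contains $\pi^e$. On the special fibre $\mathfrak V_0$, we have a finite morphism
\[\big(h_1,\dots,h_s,[g_0:\dots:g_r]\big)\colon\mathfrak V_0\lra\mathbb A^s_k\times\mathbb P^r_k,\]
along which $\O(1)$ pulls back to $\cI/\pi\cI$.

\emph{Step 2: lifting functions.} By Serre vanishing, $H^1(\mathfrak V_0,\cI^n/\pi\cI^n)=0$ for some $n\geq1$. It follows that for every $m$, all global sections of $\cI^n/\pi^m\cI^n$ lift to $\cI^n$. In particular, the $g_a^n$ lift to sections $G_a$ of $\cI^n$. These generate $\cI^n$, so they are functions on $V$ without common zeros.

Put $q=p^{en}$. The $q$-th powers of local lifts of $h_l$ agree modulo $\pi^{en+1}$. After multiplication by $\pi^{en}$, they thus define a section of $\cI^n/\pi^{en+1}\cI^n$. Lift this section and divide by $\pi^{en}$. We obtain $H_l\in\O(\mathfrak V)$ with $H_l\equiv h_l^q\bmod\pi$.

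The morphism $(H,[G])\colon V\to\D^s\times\mathbb P^r$ is finite, because its reduction is finite. So $V$ is proper over $\D^s$, and $(H,G)\colon V\to\D^{s+r+1}$ is proper with finite fibres. Such a morphism is finite \cite[Section~9.6.3]{BGR84}. Hence $V$ is affinoid.
\end{proof}

\section{De Rham period sheaves on towers}

We now prove Theorem~\ref{t:main} and the remaining parts of Theorem~\ref{t:structure}.

Keep Setup~\ref{setup}, for the moment with no assumption on the different. Put $\bB=B_{\mathrm{dR}}^+(S)$, $t=\log[\epsilon]$ and $u_j=\log(T_j/[T_j^\flat])$. By \cite[Theorem~6.5, Proposition~6.10]{Sch13}, we have
\[\bO:=\OB(\wt U\times_UU_\infty)=\bB[[u_1,\dots,u_d]],\qquad\Fil^n\bO=(t,u_1,\dots,u_d)^n.\]
Thus $\gr^n\bO=S\otimes_{\Q_p}P_n$ as $\Gamma$-modules, and $\OB(\wt U)=\bO^\Gamma$. Each $\bO/\Fil^n$ is a $\Q_p$-Banach algebra with a continuous $\Gamma$-action, so $\bO$ is a Fr\'echet space. The connection is $\sum\partial_j\otimes d\log T_j$, where $\partial_j=\partial/\partial u_j$. The operator $\partial_j$ is continuous, commutes with $\Gamma$, and extends $T_j\,\partial/\partial T_j$ on each $A_i\subseteq\bO$.

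\subsection{Lifting functions to the period sheaf}

\begin{Proposition}\label{p:lift}
If $\delta_x(\wt X)<\infty$ at the Shilov points of $U$, then \eqref{eq:theta} is an isomorphism over $\wt U$. The inverse $\iota\colon B\to\bO$ on global sections is continuous.
\end{Proposition}

\begin{proof}
By Proposition~\ref{p:tensor}, we have $\gr^n\bO=B\hot_KW\otimes P_n$. Lemma~\ref{l:cohomology} shows that
\[(\bO/\Fil^{n+1})^\Gamma\lra(\bO/\Fil^n)^\Gamma\]
is bijective for $n\geq1$, and that the right-hand side is $B$ for $n=1$. These are continuous bijections of Banach spaces, hence homeomorphisms. In the limit, we obtain a topological isomorphism $\bO^\Gamma\to B$. By Corollary~\ref{c:adic}, the same argument applies to $B_V$ and $S_V$ for every rational $V\subseteq U_i$, and the $\wt V$ form a basis of $|\wt U|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}(3)]
By Proposition~\ref{p:lift}, the $\partial_j$ induce continuous derivations of $B$. We thus obtain a continuous derivation $d\colon\O_{\cX}\to f^*\Omega_X$ which extends the differential of each $X_i$.

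By Proposition~\ref{p:affinoid}, any affinoid open of $\cX$ is of the form $\wt V=\Spa(B)$, where $V=\Spa(A)$ is affinoid and $\varinjlim\O(V_j)$ is dense in $B$. Let $D\colon B\to M$ be a continuous $K$-derivation to a Banach $B$-module. By the universal property of $\Omega_A$ \cite[Section~1.6]{Hub96}, there is a unique $B$-linear map $h\colon B\otimes_A\Omega_A\to M$ such that $D-h\circ d$ vanishes on $A$. It is continuous because its source is finite projective. The derivation $D-h\circ d$ vanishes on each $\O(V_j)$, since these rings are \'etale over $A$. By density, it is zero.
\end{proof}

\subsection{Recovering the different}
For the converse, we use the relation between $B_{\mathrm{dR}}^+/t^2$ and K\"ahler differentials due to Fontaine and Colmez \cite{Fon82,Col94}. For imperfect residue fields, the relevant modules of differentials were studied by Hyodo \cite{Hyo86}. We recall what we need.

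\begin{Lemma}\label{l:omega}
Let $L=\cH(x)$ for a divisorial point $x$, and let $\Omega=\Omega_{\O_{\overline L}/\O_L}$.
\begin{enumerate}
\item There are units $s_0,\dots,s_d\in\O_L^\times$ with compatible $p$-power roots such that $\Omega$ is generated by the $d\log s_j^{1/p^n}$.
\item Let $L'\subseteq\overline L$ be finite over $L$. If $p^c\,da=0$ in $\Omega$ for all $a\in\O_{L'}$, then $v(\mathfrak D_{L'/L})\leq(d+1)c$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Choose a Cohen subring $\O_0\subseteq\O_L$ and lifts $s_1,\dots,s_d\in\O_0$ of a $p$-basis of the residue field. Put $s_0=1$, with roots $\zeta_{p^n}$. Adjoining all these roots to $\O_0$ gives a non-discrete valuation ring $\O_\infty$ such that Frobenius is surjective on $\O_\infty/p$. By \cite[Proposition~6.6.6]{GR03}, this implies $\Omega_{\O_{\overline L}/\O_\infty}=0$. Hence the stated elements generate $\Omega_{\O_{\overline L}/\O_0}$, and thus its quotient $\Omega$.

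(2) Finite extensions of complete discrete valuation rings of characteristic $0$ are generically \'etale complete intersections. Their cotangent complexes are therefore concentrated in degree $0$, so $\Omega_{\O_{L'}/\O_L}$ injects into $\Omega$. For the same reason, the different is the zeroth Fitting ideal of $\Omega_{\O_{L'}/\O_L}$. This module is killed by $p^c$. It has $d+1$ generators, given by a uniformiser and lifts of a $p$-basis. The bound follows.
\end{proof}

\begin{Proposition}\label{p:converse}
If $\theta\colon\OB(\wt U)\to\Oh(\wt U)$ is bijective, then $\delta_x(\wt X)<\infty$ at every Shilov point $x$ of $U$.
\end{Proposition}

\begin{proof}
\emph{Step 1: a uniform bound.} Let $\bP=\bO/\Fil^2$. This is a square-zero extension of $S$ by $E=St\oplus\bigoplus_jSu_j$. Put $E^+=S^\circ t\oplus\bigoplus_jS^\circ u_j$. The map $\bO^\Gamma\to S^\Gamma$ is a continuous bijection of Fr\'echet spaces, so it has a continuous inverse. Hence the image of $\bigcup_iA_i^\circ$ in $\bP$ is bounded. The image of $A_{\inf}(S^\circ)$ is also bounded, and it surjects onto $S^\circ$. For large $c$, the subring
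\[\bP^+:=\operatorname{im}\big(A_{\inf}(S^\circ)\big)+p^{-c}E^+\subseteq\bP\]
therefore contains all the $A_i^\circ$ and is an extension of $S^\circ$ by $p^{-c}E^+$.

\emph{Step 2: a derivation.} Let $L=\cH(x)$, let $C$ be the completion of $\overline L$, and fix a point $\overline x\colon\Spa(C)\to U_\infty$ above $x$. Define $\bP_C$, $\bP_C^+$, $E_C$ and $E_C^+$ by the same formulas with $C$ in place of $S$, using the same $c$. The ring $\bP_C^+$ is a $p$-adically complete square-zero extension of $\O_C$. So the map $A^\circ\to\bP_C^+$ given by $\overline x$ extends to the completed localisation $\O_L$. As $\overline L/L$ is separable, it extends further to a unique map $\overline L\to\bP_C$ lifting $\overline L\subseteq C$. We obtain an $\O_L$-linear derivation
\[D\colon\O_{\overline L}\lra\theta^{-1}(\O_C)/\bP_C^+=E_C/p^{-c}E_C^+.\]

Let $y\in U_i$ lie above $x$. Choose a lift of $\overline x$ to $\wt U\times_UU_\infty$ that passes through $y$. It defines an embedding $\cH(y)\subseteq\overline L$ and a map $\bP^+\to\bP_C^+$. The two resulting maps $A_i\to\bP_C$ agree, because $A_i$ is \'etale over $A$. Since $\O_{\cH(y)}$ is generated by $\O_L$ and $A_i^\circ$, Step~1 shows that $D$ vanishes on $\O_{\cH(y)}$.

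\emph{Step 3: the kernel.} By Lemma~\ref{l:omega}(2), it remains to show that a fixed power of $p$ kills the kernel of the linear map $D'\colon\Omega\to E_C/p^{-c}E_C^+$ induced by $D$.

For $s\in\O_L^\times$ with a system of $p$-power roots $s^\flat$, put $\ell(s)=s/[s^\flat]-1\in E_C$. In $\bP_C$, we have $s^{1/p^n}=[(s^\flat)^{1/p^n}](1+p^{-n}\ell(s))$. Therefore
\[D'(d\log s^{1/p^n})=p^{-n}\ell(s).\]
We have $\ell(T_j)=u_j$, and $\ell(1)=-t$ for the system of roots $\epsilon$. Hence $D'$ is surjective. By Lemma~\ref{l:omega}(1), the $d+1$ vectors $\ell(s_0),\dots,\ell(s_d)$ must then span $E_C$, so they form a basis. Choose $c'$ with $p^{-c}E_C^+\subseteq p^{-c'}\sum\O_C\ell(s_j)$.

Any $\omega\in\Omega$ can be written as $\sum a_j\,d\log s_j^{1/p^n}$ for some $n$. If $D'(\omega)=0$, then all $p^{c'-n}a_j$ are integral, and so
\[p^{c'}\omega=\sum_j p^{c'-n}a_j\,d\log s_j=0.\]
We conclude that $\delta_x(\wt X)\leq(d+1)c'$.
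\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Clearly (2) implies (3), and (3) implies (1) by Proposition~\ref{p:lift}. Every divisorial point is a Shilov point of a small affinoid, so (1) implies (2) by Proposition~\ref{p:converse}.
\end{proof}

\subsection{Lattices and filtrations}
Let $G\subseteq\GL(\Lambda)$ be a connected linear algebraic group over $K$, and let $\mu$ be a cocharacter of $G$. Let $F_\mu^a\subseteq\Lambda$ be the sum of the weight spaces of weight at least $a$, and let $\Fl_\mu$ be the $G$-orbit of the filtration $F_\mu$. The map $G\to\Fl_\mu$ has Zariski-local sections, given by $G(K)$-translates of the open cell.

Let $\Gr_\mu$ be the $v$-sheaf of lattices that are $v$-locally of the form $g\mu(\xi)^{-1}(\Lambda\otimes\BdR)$, where $g\in G(\BdR)$ and $\xi$ generates $\ker\theta$. The Bia\l{}ynicki-Birula map sends $\cL\in\Gr_\mu(S)$ to the filtration by direct summands
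\[F^a(\cL)=\operatorname{im}\big(t^a\cL\cap\Lambda_{\bB}\to\Lambda_S\big);\]
see \cite[Proposition~3.4.3]{CS17}. A filtration $F$ of $\Lambda\otimes\O_{\cX}$ satisfies \emph{Griffiths transversality} if $dF^a\subseteq F^{a-1}\otimes f^*\Omega_X$ for all $a$. If only the conjugacy class of $\mu$ is defined over $K$, the result below follows from the case treated here by Galois descent.

\begin{proof}[Proof of Theorem~\ref{t:structure}(4)]
The structure sheaves of $\cX$ and $\cX^\diamondsuit$ agree on all opens. Covering $\Fl_\mu$ by affine opens, we deduce that $\Fl_\mu(\cX^\diamondsuit)=\Fl_\mu(\cX)$. The remaining statement is local. We may thus assume that we are in Setup~\ref{setup}, and that the filtration in question is $F=gF_\mu$ with $g\in G(B)$. The points of $\Gr_\mu(\wt U)$ are the $\Gamma$-stable lattices in $\Gr_\mu(S)$.

Let $\iota_0\colon B\to\bB$ be $\iota$ followed by evaluation at $u=0$. Then $\iota(b)=\sum_m\iota_0(\partial^mb)u^m/m!$ in multi-index notation. Since $\iota(b)$ is $\Gamma$-invariant, $\iota_0(b)$ is fixed by $\Gamma_0$, and for $\gamma=\prod\gamma_j^{n_j}\in\Delta$ we have
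\begin{equation}\label{eq:taylor}
\gamma\,\iota_0(b)=\sum_{m\geq0}\frac{t^m}{m!}\,\iota_0\Big(\big(\textstyle\sum_jn_j\partial_j\big)^mb\Big).
\end{equation}
The lattice
\[\cL_F:=\iota_0(g)\mu(t)^{-1}\Lambda_{\bB}=\sum_at^{-a}\iota_0(F^a)\bB\]
maps to $F$. If $F$ satisfies Griffiths transversality, then $\cL_F$ is $\Gamma$-stable by \eqref{eq:taylor}. So such filtrations are in the image.

Conversely, let $\cL$ be any $\Gamma$-stable lattice that maps to $F$. Put $M^a=t^a\cL\cap\Lambda_{\bB}$, so that $M^a\cap t^m\Lambda_{\bB}=t^mM^{a-m}$ for $m\geq0$. We show by induction on $a$ that
\begin{equation}\label{eq:induction}
\partial_jF^a\subseteq F^{a-1}\ \text{ for all }j,\qquad\iota_0(F^a)\subseteq M^a.
\end{equation}
This is clear for $a\ll0$. For the induction step, consider $Q=t\Lambda_{\bB}/tM^{a-1}$. Its $t$-adic filtration is finite, with graded pieces
\[(\Lambda_B/F^{a-m})\otimes_BS(m),\qquad m\geq1.\]
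Hence $Q^\Gamma=0$ by Proposition~\ref{p:tensor} and Lemma~\ref{l:cohomology}(1).

Let $z\in F^a$, choose a lift $w\in M^a$, and let $q\in Q$ be the class of $\iota_0(z)-w$. For $\gamma\in\Gamma$, we have $(\gamma-1)w\in M^a\cap t\Lambda_{\bB}=tM^{a-1}$. So $(\gamma-1)q$ is the class of $(\gamma-1)\iota_0(z)$. In the first graded piece, \eqref{eq:taylor} therefore gives $(\gamma_j-1)q=t\,\partial_jz$. Applying the $\Delta$-invariant retraction \eqref{eq:rho}, we find that $\partial_jz\in F^{a-1}$. This is the first half of \eqref{eq:induction}.

Together with \eqref{eq:taylor} and the induction hypothesis, it shows that
\[(\gamma-1)\iota_0(z)\in\sum_{m\geq1}t^mM^{a-m}\subseteq tM^{a-1}\qquad\text{for all }\gamma\in\Gamma.\]
Thus $q\in Q^\Gamma=0$, and so $\iota_0(z)\in M^a$. This proves \eqref{eq:induction}.

In particular, $F$ satisfies Griffiths transversality. Moreover, $M^a=\iota_0(F^a)\bB+tM^{a-1}$, so the $M^a$ are determined by $F$. Since $\cL=t^{-a}M^a$ for $a\gg0$, so is $\cL$.
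\end{proof}

\section{Unramified towers}

We now turn to the towers that occur in the conjectures of Howe--Klevdal.

\subsection{Ramification at classical points}
We use the following form of purity, due to Kerz--Schmidt \cite[Proposition~4.1]{KS10}. Let $Z$ be a regular, excellent and equidimensional scheme, and let $Z'$ be a finite \'etale cover of a dense open $Z^0$. Suppose that for each integral closed curve in $Z$ that meets $Z^0$, the pullback of $Z'$ extends to a finite \'etale cover of the normalisation of the curve. Then $Z'$ extends to a finite \'etale cover of $Z$.

\begin{Lemma}\label{l:purity}
Let $R$ be a regular flat $\O_K$-algebra that is topologically of finite type. If a finite \'etale cover of $\Spa(R[1/p])$ is unramified at all classical points, then it extends to a finite \'etale cover of $\Spec R$.
\end{Lemma}

\begin{proof}
We may assume that $R$ is a domain. A one-dimensional integral quotient of $R$ in which $p\neq0$ is finite over $\O_K$. Its normalisation is the ring of integers at a classical point. So the result of Kerz--Schmidt applies.
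\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:HK1}]
Let $x\in X$ be divisorial. The fibre of $|\wt X|$ over $x$ is compact. Hence there is an $i$ such that each $y\in X_i$ above $x$ has an affinoid neighbourhood $\Spa(A)$ over which all $X_j\to X_i$ are unramified at classical points. After shrinking, $y$ is a Shilov point and corresponds to a prime $\mathfrak p\subseteq A^\circ$ of height one.

As $A^\circ$ is normal and excellent, there is an $h\notin\mathfrak p$ such that $A^\circ[1/h]$ is regular. Its $\pi$-adic completion $R$ is then regular as well. By Lemma~\ref{l:purity} applied to $R$, all $X_j\to X_i$ are unramified above $y$. Thus $\delta_x(\wt X)$ is attained at level $i$, and so it is finite.
\end{proof}

\subsection{Extension to a formal model}

\begin{Proposition}\label{p:model}
Let $Y$ be a smooth quasi-compact quasi-separated rigid space over $K$. Let $H$ be a torsion-free profinite group, and let $\wt Y\to Y$ be an $H$-torsor with finite inertia at every classical point. Then $\wt Y$ extends to a pro-finite-\'etale $H$-torsor on a formal model of $Y$.
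\end{Proposition}

\begin{proof}
Since $H$ is torsion-free, the torsor is unramified at all classical points. We may assume that $Y$ is connected. By Hartl \cite{Har03}, there is a surjective \'etale map $Y'\to Y$ such that $Y'$ is quasi-compact and has a strictly semistable formal model over the integers of a finite extension of $K$. This model is regular, so the pullback of $\wt Y$ extends to it by Lemma~\ref{l:purity}.

By the flattening theorem \cite[Theorem~5.2]{BL93}, the map $Y'\to Y$ has a flat model $\mathfrak Y'\to\mathfrak Y$ such that $\mathfrak Y'$ dominates the semistable model. After base change to the normalisation, we may assume that $\mathfrak Y$ is normal. The morphism is surjective, because every closed point of $\mathfrak Y$ is the specialisation of a classical point. It has finite fibres, because it is flat and both special fibres have the same pure dimension. We show that $\wt Y$ extends to $\mathfrak Y$.

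Let $\Spf R\subseteq\mathfrak Y$ be an affine open, and let $\widehat R$ be the completed strict henselisation of $R$ at a maximal ideal. This is a normal domain, by excellence. Let $\widehat R'$ be the corresponding ring at a point of $\mathfrak Y'$ above it. Then $\widehat R'$ is finite flat over $\widehat R$. The torsor over $\Spec\widehat R[1/p]$ becomes trivial over $\widehat R'[1/p]$, because it extends to the strictly henselian ring $\widehat R'$. Hence its monodromy group is a finite subgroup of $H$, and so it is trivial.

Let $R_j$ be the normalisation of $R$ in a finite level of $\wt Y$. By excellence, $R_j\otimes_R\widehat R$ is normal, so it is a product of copies of $\widehat R$. As this holds at every maximal ideal, $R_j$ is finite \'etale over $R$. These normalisations glue and define the required torsor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Sen}]
If (1) holds, then the stalk of $\mathbb L$ at a classical point becomes trivial as a semilinear representation over the completed algebraic closure, after restriction to an open subgroup of the Galois group. So (2) holds by Sen's theorem \cite{Sen80}.

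Over $Y$, the bases of $\mathbb L$ that lift the given basis of $\mathbb L/2p$ form a torsor under the torsion-free group $1+2pM_n(\Z_p)$. Hence (2) implies (3) by Proposition~\ref{p:model}.

Assume (3). Let $\Spf R$ be an affine open of the model, and let $R'$ be the completed ring of the $\GL_n(\Z_p)$-torsor of bases of $\mathbb L$ over it. By Galois descent modulo each power of $p$, there is a finite projective $R$-module $M$ with an equivariant isomorphism $M\otimes_RR'\cong\Z_p^n\otimes R'$. Thus $\mathbb L\otimes\Oh$ is free locally on $Y$, which gives (1).
\end{proof}

\subsection{Variations of $p$-adic Hodge structure}\label{s:variations}
We recall the objects of \cite{HKII,HK26} in the form that we use. Let $\mathbb V$ be a de Rham $\Q_p$-local system on $X$, with associated vector bundle with connection $D_{\mathrm{dR}}(\mathbb V)$. By \cite[Section~7]{Sch13}, the sheaf
\[\big(D_{\mathrm{dR}}(\mathbb V)\otimes\OB\big)^{\nabla=0}\]
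is a $\BdR$-lattice in $\mathbb V\otimes\mathbb B_{\mathrm{dR}}$ with reduction $D_{\mathrm{dR}}(\mathbb V)\otimes\Oh$. Modifying $\mathbb V\otimes\O$ by this lattice gives a vector bundle $\mathcal E(\mathbb V)$ on the relative Fargues--Fontaine curve. Its restriction to the divisor $\infty$ defined by the untilt is $D_{\mathrm{dR}}(\mathbb V)\otimes\Oh$.

A \emph{variation of $p$-adic Hodge structure} is a finite direct sum $\bigoplus_{\lambda\in\Q}\mathbb V_\lambda$ of de Rham local systems such that $\mathcal E_\lambda:=\mathcal E(\mathbb V_\lambda)$ is semistable of slope $\lambda$ at each geometric point. We index the summands by slopes rather than weights. After a finite unramified extension of $K$, the endomorphism algebras $D_\lambda$ of the stable bundles $\O(\lambda)$ that occur are constant. On a connected $X$, the associated covering space is then
\[P=\prod_\lambda\operatorname{Isom}\big(\O(\lambda)^{n_\lambda},\mathcal E_\lambda\big),\]
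where the $n_\lambda$ are determined by the ranks. By \cite[Theorem~II.2.19]{FS21}, it is a pro-\'etale torsor under $J=\prod_\lambda\GL_{n_\lambda}(D_\lambda)$. For compact open $H\subseteq J$, the quotient $P/H$ is \'etale over $X$, hence a smooth rigid space.

\begin{proof}[Proof of Corollary~\ref{c:HK2}]
The faithful representation $\bigoplus_\lambda D_\lambda^{n_\lambda}$ of $J$ defines a $\Q_p$-local system $\mathbb L$ on $X$. On the Fargues--Fontaine curve, it corresponds to the bundle $\bigoplus_\lambda\O(\lambda)^\vee\otimes\mathcal E_\lambda$ of slope $0$. The bundle $\O(\lambda)$ comes from an isocrystal over $\mathbb F_p$, so its restriction to $\infty$ is free, say of rank $r_\lambda$. Restricting to $\infty$, we therefore obtain
\[\mathbb L\otimes\Oh\cong\bigoplus_\lambda D_{\mathrm{dR}}(\mathbb V_\lambda)^{r_\lambda}\otimes\Oh.\]
By Sen's theorem, inertia at each classical point acts on $\mathbb L$ through a finite quotient. As the representation is faithful, $P\to P/H$ has finite inertia at each classical point. The first statement now follows from Proposition~\ref{p:model}, and the second from Corollary~\ref{c:HK1}.
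\end{proof}

\end{document}
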